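\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*),itemsep=1pt}

\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\V}{\mathfrak{V}}
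\newcommand{\g}{\mathfrak{g}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\lat}{\tfrac1N\Z}
\newcommand{\bd}{\partial}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\title{On Weightings and the Reduction of Singularities\\ of Vector Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every real or complex analytic vector field, in any dimension, admits a local reduction of singularities by weighted blow-ups. A neighbourhood of any point is covered by finitely many finite sequences of local weighted blow-ups, after which the vector field is an exceptional factor times a vector field without nilpotent zeros. Results of this kind were known in dimensions two and three.

We begin by attaching a maximal weighting and a critical weight to a filtered family of functions and vector fields. We then show that at the critical weight there is either a hypersurface of maximal contact, or an iterated bracket with a non-zero eigenvalue. In the second case we produce maximal contact by blowing up approximate eigenfunctions of this bracket. The theorem is local: we do not construct a global modification.
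\end{abstract}

\section{Introduction}

The aim of this paper is to apply the theory of weightings, as developed by Loizides and Meinrenken \cite{LM,LM2} and by Hudson \cite{Hud}, to the reduction of singularities of vector fields.

\subsection{Background}

\subsubsection{Elementary singularities}

A vector field $X$ is \emph{nilpotent} at $p$ if $X(p)=0$ and the linear part of $X$ at $p$ is nilpotent. Otherwise it is \emph{elementary} at $p$. The problem of reduction of singularities is to make an analytic vector field elementary everywhere, by blowing up and dividing by the exceptional divisors.

In dimension two this is Seidenberg's theorem \cite{Sei}. In dimension three, Cano \cite{Can} gave local strategies which allow formal centres. An example of Sanz and Sancho (see \cite{Pan}) shows that ordinary blow-ups along convergent centres do not suffice. Using weighted blow-ups, Panazzolo \cite{Pan} solved the real three-dimensional problem, and McQuillan and Panazzolo \cite{MP} solved the complex one. Cano, Roche and Spivakovsky \cite{CRS} treated dimension three through local uniformization. We know of no earlier theorem, local or global, covering arbitrary vector fields in a dimension greater than three.

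\subsubsection{Weighted blow-ups and maximal contact}

For ideals, weighted blow-ups give a short resolution algorithm in all dimensions, due to Abramovich, Temkin and W\l odarczyk \cite{ATW} and to McQuillan \cite{McQ}. Like Hironaka's method \cite{Hir}, it rests on \emph{maximal contact}: a suitable derivative of an element of the ideal is a coordinate whose weight is forced, and one continues by induction on its zero set.

Vector fields do not provide such a coordinate. Raising the weight of $x_i$ improves the terms in which $x_i$ is a coefficient, but worsens those containing $\bd/\bd x_i$. The constraints on the weights therefore form cycles, which need not pass through any distinguished function.

\subsubsection{Weightings and singular Lie filtrations}

A weighting of a manifold filters its functions and its vector fields \cite[\S2.6]{Hud}, and a vector field of positive filtration degree can be divided by a power of the parameter on the weighted deformation space \cite[\S2.5]{Hud}. Conversely, a singular Lie filtration determines a weighting \cite[Theorem 4.1]{LM2}. This construction, which extends the privileged coordinates of Bella\"iche \cite{Bel}, is the one by which Hudson integrates Lie filtrations to multiplicative weightings. Recent accounts are given in \cite{Loi,Mei}. We shall use it with filtrations that also have terms of \emph{positive} degree. It then detects, through iterated brackets, whether a vector field admits a weighting of a prescribed size.

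\subsection{Overview and Summary of Results}

Let $\K$ be $\R$ or $\C$. A \emph{local weighted blow-up} is a map which, in suitable analytic coordinates on an open set, has the form
\begin{equation}\label{eq:chart}
 x_j=\xi_j\,t^{m_j},\qquad x_i=(\xi_i+x_i')\,t^{m_i}\quad(i\ne j).
\end{equation}
Here the $m_i\ge0$ are integers, $\xi\in\K^n$ satisfies $\xi_i=0$ whenever $m_i=0$, and $\xi_j\neq0$. Its \emph{centre} is $\{x_i=0: m_i>0\}$ and its \emph{exceptional function} is $t$. It parametrizes a slice for the zoom action on the weighted deformation space. Our main result is the following.

\begin{theorem*}[= Theorem \ref{thm:main}]
Let $X$ be a non-zero germ of a $\K$-analytic vector field at $0\in\K^n$. There are finitely many maps $\pi_k:U_k\to\K^n$, each a finite composition of local weighted blow-ups, and compact sets $C_k\subseteq U_k$, such that
\begin{enumerate}
\item $\bigcup_k\pi_k(C_k)$ is a neighbourhood of $0$;
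\item $\pi_k^*X=\theta_kX_k$, where $\theta_k$ is a product of powers of the exceptional functions, and $X_k$ is an analytic vector field preserving the ideal $(\theta_k)$;
\item $X_k$ is elementary at every point of $U_k$;
\item each centre consists of nilpotent points of the divided vector field at that stage.
\end{enumerate}
\end{theorem*}

One can also make $\theta_k$ a normal crossings divisor (Corollary \ref{cor:snc}). The theorem is local in the manner of the uniformization theorems in \cite{BM88}. The maps \eqref{eq:chart} are ramified, as are the charts of an orbifold blow-up, and we do not claim that they glue to one proper bimeromorphic map.

\subsubsection{Overview of Sections 2 and 3}

The induction requires a larger class of objects, called \emph{systems}: sets of functions and vector fields with prescribed degrees. In Section \ref{sec:systems} we define the \emph{critical weight} of a system, which is the least possible value of the largest weight. It satisfies an ascending chain condition. In Section \ref{sec:blowups} we formulate resolution as a game, in the tradition of \cite{Spi,Can}, and adapt Hironaka's coefficient ideals to systems possessing a \emph{contact pair}.

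\subsubsection{Overview of Sections 4 and 5}

Section \ref{sec:loops} explains what takes the place of maximal contact.

\begin{theorem*}[= Theorem \ref{thm:loop}]
At its critical weight, a system has a contact pair or a \emph{loop}, that is, a sum of brackets of vector fields of opposite non-zero degrees whose linear part is not nilpotent.
\end{theorem*}

In Section \ref{sec:reduction} we turn a loop $h$ into a contact pair. Any function can be given maximal contact artificially, by prescribing for it the largest weight that it can have. The induction on dimension then converts it into an exceptional monomial times a function of weight zero. If the function is an eigenfunction of $h$, the logarithmic derivative of that monomial gives a genuine contact pair. Exact eigenfunctions may diverge, so we first arrange that approximate ones suffice.

\begin{theorem*}[= Theorem \ref{thm:game}]
Every system is resolvable.
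\end{theorem*}

Two algebraic lemmas are proved in the appendix.

\section{Systems and their Weightings}\label{sec:systems}

Throughout, $R=\K\{x_1,\dots,x_n\}$, with maximal ideal $\m$ and completion $\widehat R$, and $\X$ is the module of germs of analytic vector fields. Functions are also viewed as multiplication operators.

\subsection{Definition of a System}

A \emph{weighting} is given by coordinates $x_1,\dots,x_n$ centred at the origin and a vector $w\in\R_{\ge0}^n$. We denote it by its valuation
\[ v(f)=\min\{a\cdot w: x^a\text{ occurs in }f\},\]
and call $\max_iw_i$ its \emph{top weight}. For integral $w$ this is the germ of a weighting in the sense of \cite{LM}. An operator $L$ has \emph{degree $\ge\mu$} if $v(Lf)\ge v(f)+\mu$ for all $f$. For a vector field this means that each monomial $x^a\bd_i$ occurring in it satisfies
\begin{equation}\label{eq:ineq}
 a\cdot w-w_i\ge\mu .
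\end{equation}
The same holds for a function if we put $\bd_0=1$ and $w_0=0$.

\begin{definition}
A \emph{system} with denominator $N$ is a set $\cS$ of pairs $(L,\mu)$, where $L$ is a function or a vector field and the \emph{levels} $\mu\in\lat$ are bounded above. A weighting is \emph{admissible} if $L$ has degree $\ge\mu$ for all $(L,\mu)\in\cS$.
\end{definition}

A \emph{word} is a product of elements of $\cS$ and of arbitrary functions, the latter being given level $0$. Its level is the sum of the levels of its factors. Let $\D_\mu=\D_\mu(\cS)$ be the span of the words of level $\ge\mu$, and put
\[ \F_\mu=\D_\mu\cap R,\qquad \V_\mu=\D_\mu\cap\X,\qquad J=\bigcup_{\mu>0}\F_\mu .\]
These are $R$-modules, $\F_\mu=R$ for $\mu\le0$, and $\D_\mu\D_\nu\subseteq\D_{\mu+\nu}$. Since $Z(\phi)=[Z,\phi]$, we have $\D_\mu(\F_\nu)\subseteq\F_{\mu+\nu}$. In particular
\begin{equation}\label{eq:lie}
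 \V_\mu(\F_\nu)\subseteq\F_{\mu+\nu},\qquad[\V_\mu,\V_\nu]\subseteq\V_{\mu+\nu}.
\end{equation}
We call $\cS$ \emph{proper} if $J\ne R$, that is, if $Wf(0)=0$ for all $f$ and all words $W$ of positive level. For an admissible weighting all elements of $\D_\mu$ have degree $\geq \mu$. Hence a system with an admissible weighting, even a formal one, is proper.

For a real number $c\ge0$ let
\[ \cS[c]=\cS\cup\{(\bd_1,-c),\dots,(\bd_n,-c)\}.\]
A weighting is admissible for $\cS[c]$ exactly when it is admissible for $\cS$ and has top weight $\le c$. The definitions above make sense for $\cS[c]$ even if $c$ is irrational.

\begin{examples}
\begin{enumerate}
\item A system consisting of functions is essentially an idealistic exponent in the sense of \cite{Hir}.
\item Generators of a singular Lie filtration form a system with non-positive levels.
\item A vector field $X$ defines the system $\{(X,1)\}$.
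\end{enumerate}
\end{examples}

\begin{lemma}\label{lem:nil}
Suppose that $Xt_i=f_it_i$ with $t_i\neq 0$, for $i=1,\dots,r$. The system $\{(X,1),(f_1,1),\dots,(f_r,1)\}$ has an admissible weighting if and only if $X$ is nilpotent at the origin.
\end{lemma}

\begin{proof}
If $X$ has degree $\ge1$, then $X(R)\subseteq\m$ and $X^k(R)\subseteq\m^2$ for large $k$, so $X$ is nilpotent. Conversely, a nilpotent $X$ acts nilpotently on each $\m^k/\m^{k+1}$, which forces $f_i(0)=0$. Choose coordinates with $Xx_i\in\operatorname{span}(x_{i+1},\dots,x_n)+\m^2$. Then $w_i=n+i$ is admissible.
\end{proof}

\subsection{The Maximal Weighting}

The following is the construction of \cite{Bel,LM2} at a point. We include the proof because we need positive levels and functions.

\begin{proposition}\label{prop:LM}
Let $\F_\mu\subseteq R$ and $\V_\mu\subseteq\X$, $\mu\in\R$, be decreasing families of subspaces satisfying \eqref{eq:lie}, whose elements of positive level vanish at the origin. Let $T_\mu=\V_\mu|_0$, and suppose that $T_{-c}=\K^n$ and $T_\mu=\bigcap_{\nu<\mu}T_\nu$ for all $\mu$. Choose $Z_i\in\V_{-w_i}$, with $c\ge w_1\ge\dots\ge w_n\ge0$, so that $\{Z_i(0):-w_i\ge\mu\}$ is a basis of $T_\mu$ for every $\mu$. Then there are coordinates in which
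\begin{equation}\label{eq:exp}
 f=\sum_a\frac{x^a}{a!}\,(Z^af)(0),\qquad Z^a=Z_1^{a_1}\cdots Z_n^{a_n}.
\end{equation}
For these coordinates and the weights $w$, all elements of $\F_\mu$ and $\V_\mu$ have degree $\ge\mu$. The same holds over $\widehat R$.
\end{proposition}

\begin{proof}
The coordinates are obtained by flowing out from the origin along $Z_1,\dots,Z_n$ in turn. We claim that if $W$ is a product of elements of the given spaces, of total level $\mu$, then $f\mapsto Wf(0)$ is a linear combination of the functionals $f\mapsto Z^af(0)$ with $a\cdot w\le-\mu$.

We use induction on the number of factors. By \eqref{eq:lie}, permuting the factors changes $W$ by shorter products of the same level. If a factor is a function, move it to the left. There it contributes a constant, which is zero if its level is positive, and otherwise the remaining product has level $\ge\mu$. If all factors are vector fields, write each factor of level $\nu$ as a constant linear combination of the $Z_i$ with $-w_i\ge\nu$, plus an element of $\V_\nu$ vanishing at $0$. A product containing a factor of the last kind vanishes at $0$ once this factor is moved to the left. The other products can be reordered into some $Z^a$. This proves the claim.

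Now let $L$ have level $\mu$, and suppose $Z^aLf(0)\neq0$. By the claim, $Z^bf(0)\ne0$ for some $b$ with $b\cdot w\le a\cdot w-\mu$. Hence $v(Lf)\ge v(f)+\mu$.
\end{proof}

If $c\in\lat$ and $\cS[c]$ is proper, the proposition applies to $\cS[c]$. It gives an admissible weighting $v$ with weights in $\lat\cap[0,c]$. Any other admissible weighting $v_1$ satisfies $v_1\le v$, because $Z^af(0)\ne0$ implies $v_1(f)\le a\cdot w$. We call $v$ the \emph{maximal weighting} of $\cS[c]$.

\begin{definition}
A \emph{contact pair} of level $\alpha\in\lat$, $\alpha\ge0$, consists of $y\in\F_\alpha$ and $Z\in\V_{-\alpha}$ with $Zy(0)\ne0$.
\end{definition}

\begin{lemma}\label{lem:artificial}
Let $\cS[c]$ be proper, with $c\in\lat$, and let $v$ be its maximal weighting.
\begin{enumerate}
\item If $0<\alpha=v(g)<\infty$, then $\cS[c]\cup\{(g,\alpha)\}$ has a contact pair.
\item If $\cS[c]$ has no contact pair, then all weights of $v$ are positive, all elements of $\V_0$ vanish at the origin, and $v(\phi)>\mu$ whenever $\phi\in\F_\mu$ and $\mu>0$.
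\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $a$ with $a\cdot w=\alpha$ and $Z^ag(0)\ne0$, and write $Z^a=Z_iW$. Then $Wg$ lies in $\F_{w_i}$ of the enlarged system, and forms a contact pair with $Z_i$.

(b) An element of $\V_0$ not vanishing at the origin is part of a contact pair of level $0$. This gives the first two statements. The third follows from (a), since adjoining an element of $\F_\mu$ at level $\mu$ does not change the spaces $\D_\nu$.
\end{proof}

\subsection{The Critical Weight}

\begin{definition}
The \emph{critical weight} of $\cS$ is $c(\cS)=\inf\{c\ge0:\cS[c]\text{ is proper}\}$.
\end{definition}

Thus $c(\cS)<\infty$ if and only if $\cS$ has an admissible weighting. We shall use two known facts.
\begin{itemize}
\item Chevalley's lemma \cite{Che}: if $E_1\supseteq E_2\supseteq\cdots$ are submodules of a finitely generated $\widehat R$-module $E$, then for each $k$ we have $E_j\subseteq\bigcap_iE_i+\m^kE$ for large $j$.
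\item Maclagan's theorem \cite{Mac}: an infinite set of monomial ideals in a polynomial ring contains two comparable ideals. By Ramsey's theorem and noetherianity, every infinite sequence of monomial ideals then has a weakly decreasing subsequence.
\end{itemize}

\begin{proposition}\label{prop:acc}
\begin{enumerate}
\item If $c=c(\cS)$ is finite, then $c$ is rational and $\cS[c]$ is proper.
\item Fix $n$, $N$ and an upper bound $\mu_0\in\lat$ for the levels. There is no infinite sequence of such systems with $c(\cS_1)<c(\cS_2)<\cdots<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Given formal coordinates and $0\le i\le n$, consider the points $(a,N(\mu_0-\mu))\in\N^{n+1}$ such that $x^a\bd_i$ occurs in an element of $\cS$ of level $\mu$. Let $I_i$ be the monomial ideal they generate. The inequality \eqref{eq:ineq} becomes weaker as the point increases. So the admissible vectors $w$ for these coordinates form a rational polyhedron, which depends only on $(I_0,\dots,I_n)$ and grows when these ideals shrink.

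(a) A word of positive level for $\cS[c]$ has positive level for $\cS[c']$ if $c'>c$ is close to $c$. Hence $\cS[c]$ is proper. It remains so over $\widehat R$, since $Wf(0)$ only involves finite jets. Over $\widehat R$, replace $\F_\mu$ and $\V_\mu$ by $\bigcap_{\nu<\mu}\F_\nu$ and $\bigcap_{\nu<\mu}\V_\nu$. By Chevalley's lemma the hypotheses of Proposition \ref{prop:LM} now hold, and we obtain a formal admissible weighting of top weight $\le c$. In its coordinates, the minimum $c_1\le c$ of $\max_iw_i$ over the polyhedron is rational. Since $\cS[c_1]$ is proper, $c_1=c$.

(b) For each $\cS_j$ choose coordinates realizing $c(\cS_j)$. By Maclagan's theorem there are $j<j'$ such that each of the $n+1$ ideals of $\cS_{j'}$ is contained in the corresponding ideal of $\cS_j$. Then $c(\cS_{j'})\le c(\cS_j)$.
\end{proof}

\section{Weighted Blow-ups of Systems}\label{sec:blowups}

\subsection{The Transform of a System}

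Let $w\ne0$ be the weight vector of an admissible weighting with rational weights. Choose a positive multiple $\ell$ of $N$ with $m=\ell w$ integral, and consider the germ at $(t,x')=0$ of a local weighted blow-up \eqref{eq:chart}. We write $s=t^\ell$ and $s^\mu=t^{\ell\mu}$, and we omit pull-backs from the notation.

If $\phi$ has degree $\ge\mu$ then $s^{-\mu}\phi$ is analytic. If $Z$ has degree $\ge\mu$, the formulas
\[ \frac{Zs}{s}=\frac{Zx_j}{w_jx_j},\qquad Zx_i'=s^{-w_i}Zx_i-w_i(\xi_i+x_i')\frac{Zs}{s}\]
show that $Z'=s^{-\mu}Z$ and $f_Z=Z'(s)/s$ are analytic.

\begin{definition}
The \emph{transform} $\cS'$ consists of $(s^{-\mu}\phi,\mu)$ for each function $(\phi,\mu)\in\cS$, and of $(Z',\mu)$ and $(f_Z,\mu)$ for each vector field $(Z,\mu)\in\cS$.
\end{definition}

The dimension, the denominator and the set of levels are unchanged.

\begin{lemma}\label{lem:transform}
If $\mu,\gamma\in\lat$ and $W\in\D_\mu(\cS)$, then $s^{-\mu-\gamma}Ws^\gamma\in\D_\mu(\cS')$.
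\end{lemma}

\begin{proof}
This is clear for a function in $\cS$, and for a vector field $(Z,\mu)\in\cS$ the operator is $Z'+\gamma f_Z$. For a word of level $\mu$, insert powers of $s$ between the factors. A word of higher level acquires an extra positive power of $s$.
\end{proof}

\subsection{The Resolution Game}

The positions of the game are systems. If the current system has no admissible weighting, the game is over. Otherwise we choose an admissible weighting with rational weights, and $\ell$. If all weights are zero, the game is over. If not, an opponent chooses $\xi$ and $j$ in \eqref{eq:chart}, and the transform is the next position.

\begin{definition}
A system is \emph{resolvable} if we have a strategy for which every play is finite.
\end{definition}

If $\cT\supseteq\cS$ and the denominator of $\cT$ is a multiple of that of $\cS$, then moves for $\cT$ are also moves for $\cS$. In dimension $0$ every game is over at once.

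\subsection{Maximal Contact}

\begin{proposition}\label{prop:contact}
Suppose that all systems in dimension $n-1$ are resolvable. Then every system in dimension $n$ with a contact pair is resolvable.
\end{proposition}

\begin{proof}
Let $(y,Z)$ be a contact pair of level $\alpha$. We may assume that $y(0)=0$: for $\alpha=0$ subtract a constant, and for $\alpha>0$ the system is otherwise not proper. Divide $Z$ by $Zy$ and choose analytic coordinates $(y,x)$ with $Z=\bd_y$. By Lemma \ref{lem:transform}, adjoining $(y,\alpha)$ and $(\bd_y,-\alpha)$ changes the admissible weightings neither now nor later. So we assume that they belong to our system $\cT$.

Expand each element of $\cT$ of level $\mu$ as
\[ \phi=\sum_ky^k\phi_k\qquad\text{or}\qquad Y=\sum_ky^k(Y_k+\psi_k\bd_y),\]
with $\phi_k,\psi_k,Y_k$ defined on $H=\{y=0\}$. The \emph{coefficient system} $C(\cT)$ on $H$ consists of all
\[(\phi_k,\mu-k\alpha),\qquad(Y_k,\mu-k\alpha),\qquad(\psi_k,\mu-(k-1)\alpha).\]
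It has three properties.

\emph{(i) An admissible weighting for $C(\cT)$, extended by giving $y$ the weight $\alpha$, is admissible for $\cT$.} This follows from \eqref{eq:ineq}.

\emph{(ii) If $\cT$ has an admissible weighting $v$, then so does $C(\cT)$.} Up to the factor $k!$, the coefficients are the restrictions to $H$ of
\[\bd_y^k\phi,\qquad(\ad\bd_y)^k\big(Y-(Yy)\bd_y\big),\qquad\bd_y^k(Yy).\]
These operators commute with $y$, and their $v$-degrees are at least the levels of the coefficients. The $\bd/\bd x_i$ also commute with $y$, and have degree $\ge-c$ for a large integer $c$. Restricting words to $H$, we see that $C(\cT)[c]$ is proper. Now apply Proposition \ref{prop:LM}.

\emph{(iii) For a weighting as in (i) and a point $\xi$ with $y$-component zero, $C(\cT')$ and $C(\cT)'$ have the same linear span at each level.} Indeed, the chart is the product of a chart for $H$ with $y=s^\alpha y'$, so $\cT'$ contains $(y',\alpha)$ and $(\bd_{y'},-\alpha)$. Denoting transforms by primes, and putting $Y_{-1}=0$, we have
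\[ \phi'=\sum_ky'^k\phi_k',\qquad Y'=\sum_ky'^k\big(Y_k'+(\psi_k'-\alpha f_{Y_{k-1}})\bd_{y'}\big),\qquad f_Y=\sum_ky'^kf_{Y_k}.\]
Here $\psi_k'$ and $f_{Y_{k-1}}$ have the same level, which proves (iii).

We now follow a winning strategy for $C(\cT)$, extending each weighting as in (i). If the opponent ever chooses $\xi$ with non-zero $y$-component, then $\alpha>0$ and the transform of $y$ is a unit of positive level, so the game is over. Otherwise his move is a move in the game on $H$. Transforms depend linearly on the elements of a system, so by (iii) the two games remain in step. Suppose that the game on $H$ ends. If it ends because no admissible weighting exists, then so does ours, by (ii). If it ends with the zero weighting, then either $\alpha=0$ and ours does too, or the opponent is forced to choose a non-zero $y$-component.
\end{proof}

\section{Loops}\label{sec:loops}

Contact pairs need not exist at the critical weight. In this section we show that their absence always has the same cause.

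\begin{definition}
A \emph{loop} of a system is a finite sum
\[ h=\sum_i[A_i,B_i],\qquad A_i\in\V_{\mu_i},\quad B_i\in\V_{-\mu_i},\quad 0<\mu_i\in\lat,\]
which vanishes at the origin and whose linear part is not nilpotent.
\end{definition}

\begin{example}
Let $X=xy\,\bd_x$ and $\cS=\{(X,1)\}$. An admissible weighting has $v(xy)\ge v(x)+1$, so $c(\cS)=1$. The maximal weighting of $\cS[1]$ has $w=(1,1)$. There is no contact pair, since $v(\phi)>\mu$ for $\phi\in\F_\mu$ and $\mu>0$, and both weights are positive. The bracket $[X,\bd_y]=-x\bd_x$ is a loop.
\end{example}

We need a bound for words in the absence of loops.

\begin{lemma}\label{lem:trees}
Let $P=\bigoplus_aP_a$ be a polynomial ring whose variables have weights in $\lat\cap(0,c]$, and let $\g=\bigoplus_\mu\g_\mu$ be a graded Lie algebra of polynomial vector fields. Suppose that every element of $\mathfrak k=\sum_{\mu>0}[\g_\mu,\g_{-\mu}]$ acts nilpotently on every $P_a$. For each $\mu_0\ge0$ there is a constant $C$ with the following property. If $G_1,\dots,G_k\in\g$ are homogeneous of degrees $\le\mu_0$, and $G_1\cdots G_kf(0)\ne0$ for some $f\in P_a$, then at most $Ca$ of the $G_i$ have non-zero degree.
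\end{lemma}

\begin{proof}
See Appendix \ref{app:trees}.
\end{proof}

\begin{theorem}\label{thm:loop}
If $c=c(\cS)$ is positive and finite, then $\cS[c]$ has a contact pair or a loop.
\end{theorem}

\begin{proof}
Suppose it has neither. Enlarge $N$ so that $c\in\lat$, and let $\mu_0\ge0$ bound the levels. Let $v$ be the maximal weighting of $\cS[c]$. Its weights are positive by Lemma \ref{lem:artificial}, and they grade the polynomial ring $P$ in its coordinates.

Let $\g_\mu$ be the space of degree $\mu$ components of elements of $\V_\mu$. Then $\g=\bigoplus\g_\mu$ is a graded Lie algebra. An element of $\mathfrak k$ is the degree zero component of some $h=\sum[A_i,B_i]$ in $\V_0$. This $h$ vanishes at the origin and is not a loop, so it acts nilpotently on each $R/\m^k$. Hence its degree zero component acts nilpotently on each $P_a$, and Lemma \ref{lem:trees} applies.

Choose a rational $\epsilon>0$ with $\epsilon C\le1$. Let $\cS_0$ consist of the elements of $\g_0$ at level $0$, and the elements of $\g_\mu$ at level $\mu+\epsilon$, for $0\ne\mu\in[-c,\mu_0]$. A product $W$ of elements of $\cS_0$ with $Wf(0)\neq0$ for some $f\in P_a$ has level at most $-a+\epsilon Ca\le0$. By the Leibniz rule, the same conclusion holds for words containing functions. So $\cS_0$ is proper. The spaces $\g_{-w_i}$ contain vector fields whose values at the origin form a basis. Therefore $\V_{-c}(\cS_0)=\X$, and Proposition \ref{prop:LM} applies to $\cS_0$.

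The modules $\V_\mu(\cS_0)$ are invariant under the weighted dilations of $v$. Being $\m$-adically closed, they contain the homogeneous components of their elements. We may thus choose the vector fields $Z_i$ of Proposition \ref{prop:LM} homogeneous, say of degrees $-\widetilde w_i$. Let $x'$ and $w'$ be the resulting coordinates and weights. If $f\in P_a$, then \eqref{eq:exp} only involves exponents $b$ with $b\cdot\widetilde w=a$. So $v$, with its grading, is also given by the coordinates $x'$ and the weights $\widetilde w$.

We claim that in these coordinates $w^\delta=(1-\delta)\widetilde w+\delta w'$ is admissible for $\cS$ when $\delta>0$ is small. Consider a monomial occurring in an element of $\cS$ of level $\mu$. Functions of level $\mu\le0$ impose no condition, so we ignore them. If the monomial has $\widetilde w$-degree exactly $\mu$, then by Lemma \ref{lem:artificial}(b) it belongs to a vector field. It occurs in an element of $\g_\mu$, so its $w'$-degree is $\ge\mu$. Otherwise its $\widetilde w$-degree is $\ge\mu+1/N$, while its $w'$-degree is $\ge-c\ge\mu-(c+\mu_0)$. The claim follows, with $\delta$ independent of the monomial.

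Finally, all $w_i'$ are $\le c$. If $\widetilde w_i=c$, then $\bd/\bd x_i'\in\g_{-c}$, so $w_i'\le c-\epsilon$. Hence $w^\delta$ has top weight less than $c$. This contradicts $c=c(\cS)$.
\end{proof}

\section{Reduction of Singularities}\label{sec:reduction}

In the first three subsections we assume that all systems in dimension $n-1$ are resolvable.

\subsection{Phases and Rounds}

Let $\cS$ be a system in dimension $n$ with $0<c=c(\cS)<\infty$, and enlarge $N$ so that $c\in\lat$. We keep $c$ and $N$ fixed during a \emph{phase}, whose aim is to reach a transform $\cS'$ for which $\cS'[c]$ is not proper.

A \emph{round} is a finite sequence of moves for $\cS[c]$ and its successive transforms, where $\cS$ is the system at the start of the round. At its end, the transform of $\cS[c]$ consists of $\cS'$ and some elements of level $-c$. All of these lie in $\D_{-c}(\cS'[c])$. The next round starts from $\cS'[c]$.

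We say that we can \emph{force} a property if we have a strategy by which, after finitely many rounds, the game is over, or the phase has reached its aim, or the property holds. We may therefore assume that $\cS'[c]$ is proper at the end of each round.

The symbols $\D_\mu,\F_\mu,\V_\mu,J$ and the maximal weighting $v$ refer to $\cS[c]$. After some rounds, the primed symbols refer to $\cS'[c]$. Let $s_1,\dots,s_r$ be the functions $s$ of all blow-ups in these rounds. Put $\theta=s_1\cdots s_r$ and $s^\gamma=\prod_i s_i^{\gamma_i}$ for $\gamma\in(\lat)^r$. Repeated use of Lemma \ref{lem:transform} gives $\theta^{-\mu}s^{-\gamma}\D_\mu s^\gamma\subseteq\D_\mu'$. In particular
\begin{equation}\label{eq:rounds}
\begin{aligned}
 \phi\in\F_\mu&\implies\theta^{-\mu}\phi\in\F_\mu',\\
 Z\in\V_\mu&\implies Z':=\theta^{-\mu}Z\in\V_\mu'\quad\text{and}\quad Z'(\log s^\gamma)\in\F_\mu' ,
\end{aligned}
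\end{equation}
and $J\subseteq J'$. For a tuple of functions $g$ we write $v(g)=\min_iv(g_i)$.

\begin{lemma}\label{lem:lower}
Let $g$ be a non-zero tuple of functions and let $0<\beta\in\lat$. We can force
\[ g=s^\gamma g',\qquad v'(g')<\beta,\qquad\beta\le\gamma_i\le v(g)\ \text{ for all }i .\]
\end{lemma}

\begin{proof}
If $\alpha=v(g)<\beta$, no move is needed. Otherwise adjoin the components of $g$ to $\cS[c]$ at level $\alpha$. By Lemma \ref{lem:artificial}(a) and Proposition \ref{prop:contact}, the enlarged system is resolvable. We play its game to the end, as one round. Then $g=\theta^\alpha g_1$, and the transform of the enlarged system has no admissible weighting. The maximal weighting $v'$ is admissible for all its elements other than the components of $g_1$, so $v'(g_1)<\alpha$. Repeat with $g_1$. The values $\alpha$ decrease strictly in $\lat$, so the process stops.
\end{proof}

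The next lemma says that a pair which is a contact pair on an open set can be used to remove the zero set of $J$ over that open set.

\begin{lemma}\label{lem:pairing}
Given finitely many $\phi_i\in\F_{\beta_i}$ and $Z_i\in\V_{-\beta_i}$ with $0<\beta_i\in\lat$, we can force $Z_i\phi_i\in\sqrt{J'}$ for all $i$.
\end{lemma}

\begin{proof}
For one such pair, put $\widetilde\phi=\theta^{-\beta}\phi\in\F'_\beta$ after any number of rounds. Then
\begin{equation}\label{eq:pairing}
 Z\phi=Z'\widetilde\phi+\beta\,Z'(\log\theta)\,\widetilde\phi ,
\end{equation}
so $Z\phi\equiv Z'\widetilde\phi$ modulo $J'$. Since $J$ only grows, we may treat the pairs one at a time, and we may assume $\phi\ne0$.

Apply Lemma \ref{lem:lower} to $\phi$ and $\beta$. It gives $\widetilde\phi=m\phi'$, where $m=s^\gamma\theta^{-\beta}$ is analytic and $v'(\phi')<\beta$. By \eqref{eq:exp}, there is a product $W$ of vector fields from the spaces $\V'_\mu$, of total level $>-\beta$, such that $W\phi'$ is a unit. By the quotient rule, $\V'_\mu$ maps $\F'_\nu[1/m]$ into $\F'_{\mu+\nu}[1/m]$. Since $\phi'\in\F_\beta'[1/m]$, we get $W\phi'\in J'[1/m]$. Hence $m\in\sqrt{J'}$. On the other hand, $Z'(\log m)$ is analytic by \eqref{eq:rounds}, so $m$ divides $Z\phi$ by \eqref{eq:pairing}.
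\end{proof}

\subsection{From Loops to Contact Pairs}

\begin{lemma}\label{lem:eigen}
Let $h$ be a vector field vanishing at the origin whose linear part is not nilpotent, and let $K$ be the ideal generated by $h(R)$. For every $M$ there is a non-empty tuple $u$ of functions in $\m$ with independent differentials, and a square matrix $a$ over $R$ with $a(0)$ invertible, such that
\[ h(u)\equiv a\,u\pmod{K^M}.\]
\end{lemma}

\begin{proof}
See Appendix \ref{app:eigen}.
\end{proof}

\begin{remark}
The error term cannot be removed. For Euler's vector field $h=z^2\bd_z+(x-z)\bd_x$, the equation $u=0$ would define the centre manifold $x=\sum_{k\ge1}(k-1)!\,z^k$, which diverges. This is the reason for Step 1 below.
\end{remark}

\begin{proposition}\label{prop:key}
If $\cS[c]$ has a loop, then we can force $\cS'[c]$ to have a contact pair.
\end{proposition}

\begin{proof}
Let $h=\sum_i[A_i,B_i]$ be a loop, and let $K$ be the ideal generated by $h(R)$.

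\emph{Step 1: making $K$ negligible.} We have
\[ hx_k=\sum_iA_i(B_ix_k)-\sum_iB_i(A_ix_k).\]
The first sum lies in $J$. In the second, $A_ix_k\in\F_{\mu_i}$ and $B_i\in\V_{-\mu_i}$. By Lemma \ref{lem:pairing} we can force $K\subseteq\sqrt{J_1}$, where the index $1$ refers to the position reached. Let $\pi_1$ be the composition of the blow-ups made so far.

\emph{Step 2: choosing the eigenfunctions.} Let $u\in\m$ have $du(0)\ne0$. Multiplying $d(\pi_1^*u)=(du\circ\pi_1)\,D\pi_1$ by the adjugate of $D\pi_1$ shows that $\ord\pi_1^*u\le1+\ord\det D\pi_1$. Therefore
\[ v_1(u)\le d:=c\,(1+\ord\det D\pi_1),\]
and $d$ does not depend on $u$. Choose $M$ so large that $K^M$ pulls back into $\F_{d+1}$ at position $1$. Then choose a tuple $u$ by Lemma \ref{lem:eigen}, so that
\[ h(u)=a\,u+e,\qquad\text{with the entries of $e$ in }K^M .\]

\emph{Step 3: blowing them up.} Apply Lemma \ref{lem:lower} to $u$ at position $1$, with $\beta=1/N$. We obtain $u=mu'$ with $v'(u')=0$. Here $m$ is a product of powers $s_i^{\gamma_i}$ of the functions introduced after position $1$, and all $\gamma_i\le d$. By \eqref{eq:rounds}, applied from position $1$, the entries of $e/m$ lie in $\F'_{d+1}\subseteq J'$. Also $h\in\V_0'$, and
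\begin{equation}\label{eq:eigen}
 h(u')+h(\log m)\,u'=a\,u'+e/m .
\end{equation}

\emph{Step 4: finding the contact pair.} Suppose that $\cS'[c]$ has no contact pair. By Lemma \ref{lem:artificial}(b), $h$ vanishes at the origin and all weights of $v'$ are positive. So $v'(u')=0$ means $u'(0)\ne0$. Evaluating \eqref{eq:eigen} at the origin shows that $h(\log m)(0)$ is an eigenvalue of $a(0)$. In particular it is not zero.

Let $\theta$ refer to all blow-ups since the beginning of Step 1, and write $A_i=\theta^{\mu_i}A_i'$ and $B_i=\theta^{-\mu_i}B_i'$. Then
\[
\begin{aligned}
[A_i,B_i](\log m)={}&A_i'(B_i'\log m)-B_i'(A_i'\log m)\\
&-\mu_i(A_i'\log\theta)(B_i'\log m)-\mu_i(B_i'\log\theta)(A_i'\log m).
\end{aligned}
\]
By \eqref{eq:rounds}, the four logarithmic derivatives are analytic, and those along $A_i'$ lie in $\F'_{\mu_i}$. Thus all terms on the right except the second lie in $J'\subseteq\m$. It follows that $B_i'(A_i'\log m)(0)\ne0$ for some $i$. So $A_i'\log m$ and $B_i'$ form a contact pair, which is a contradiction.
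\end{proof}

\subsection{Termination}

\begin{theorem}\label{thm:game}
Every system is resolvable.
\end{theorem}

\begin{proof}
We use induction on the dimension. If $c(\cS)=\infty$ there is no admissible weighting, and if $c(\cS)=0$ the zero weighting is admissible. So let $0<c=c(\cS)<\infty$.

By Theorem \ref{thm:loop} and Proposition \ref{prop:key}, we can force $\cS'[c]$ to have a contact pair. By Proposition \ref{prop:contact}, one more round leads to a position where the transform of $\cS'[c]$ has no admissible weighting. Let $\cS''$ be the transform of $\cS$ at this position. Then $\cS''[c]$ is not proper, since its maximal weighting would be admissible for the transform of $\cS'[c]$. Hence every phase is finite. Unless the game is over, it ends with $c(\cS'')>c$, by Proposition \ref{prop:acc}(a).

We start a new phase from $\cS''$. All transforms of $\cS$ have the same dimension and the same levels as $\cS$. By Proposition \ref{prop:acc}(b), a play contains only finitely many phases.
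\end{proof}

\subsection{Vector Fields}

\begin{theorem}\label{thm:main}
Every non-zero germ $X$ of a $\K$-analytic vector field admits a finite covering by compositions of local weighted blow-ups with the properties (a)--(d) stated in the introduction.
\end{theorem}

\begin{proof}
Fix a winning strategy for $\{(X,1)\}$. After $r$ moves the position is
\[ \{(X',1)\}\cup\{(X'(s_i)/s_i,1):1\le i\le r\},\qquad X=s_1\cdots s_r\,X'.\]
This gives (b). Since $X'\ne0$, the zero weighting is never admissible. So every play ends at a position without admissible weighting, where $X'$ is elementary at the origin by Lemma \ref{lem:nil}. Being elementary is an open condition, which gives (c) on a small neighbourhood. A vector field of degree $\ge1$ at the origin has degree $\ge1$ at nearby points of the centre, for the translated coordinates. This gives (d), again by Lemma \ref{lem:nil}.

For each complete play, choose an open neighbourhood $U$ of the origin of the last chart on which all these statements hold, and a compact neighbourhood $C\subseteq U$ of the origin. Call a partial play \emph{good} if the images of finitely many of the sets $C$ belonging to its completions cover a neighbourhood of the origin of its own chart. Complete plays are good.

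We claim that a partial play is good if all its extensions by one move are good. Let $m$ be the integral weight vector of our move. Let $\Sigma$ be the unit sphere in the coordinates of positive weight, and let $\K^{n_0}$ be the space of the other coordinates. The map
\[ [0,\infty)\times\Sigma\times\K^{n_0}\to\K^n,\qquad(\rho,\eta)\mapsto(\rho^{m_1}\eta_1,\dots,\rho^{m_n}\eta_n),\]
where $\eta\in\Sigma\times\K^{n_0}$, sends every neighbourhood of $\{0\}\times\Sigma\times\{0\}$ onto a neighbourhood of the origin. Near $(0,\xi,0)$ it factors continuously through the chart \eqref{eq:chart}, by
\[ t=\rho\,(\eta_j/\xi_j)^{1/m_j},\qquad x_i'=\eta_i\,(\xi_j/\eta_j)^{m_i/m_j}-\xi_i .\]
The claim now follows from the compactness of $\Sigma$.

If the empty play were not good, the opponent could therefore avoid good plays forever. This contradicts the choice of strategy, and proves (a).
\end{proof}

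For the last statement we use canonical principalization \cite[Theorem 1.10 and \S13]{BM97}. Over a relatively compact open set, a non-zero analytic ideal becomes the ideal of a normal crossings divisor after finitely many blow-ups with smooth centres, and these centres are invariant under local isomorphisms preserving the ideal.

\begin{corollary}\label{cor:snc}
After composing each $\pi_k$ with finitely many ordinary blow-ups along invariant centres, properties (a), (b) and (c) still hold, and $\theta_k$ defines a normal crossings divisor.
\end{corollary}

\begin{proof}
Let $\sigma$ be the canonical principalization of $(\theta_k)$ over a neighbourhood of $C_k$. It is proper and surjective. The local flow of $X_k$ preserves $(\theta_k)$, and hence the centres. So $X_k$ lifts to an analytic vector field $\widetilde X$ preserving $(\sigma^*\theta_k)$.

Suppose that $\widetilde X$ is nilpotent at $q$. Then $X_k$ vanishes at $\sigma(q)$, where it has a non-zero eigenvalue. The Fitting decompositions of $X_k$ on the spaces $\widehat R/\m^i$ give a non-zero formal function $g$ lying in $X_k^j(\widehat R)$ for all $j$. Then $\sigma^*g$ lies in the image of every power of $\widetilde X$, so $\sigma^*g=0$. This is impossible, since blow-ups are injective on formal functions.
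\end{proof}

\section{Outlook}

We finish with two questions which the argument leaves open. Our strategy involves choices of contact pairs, loops and eigenfunctions, and the resulting centres are only defined near a point.

\begin{problem}
Make these choices functorially, so as to obtain a proper modification of a compact manifold by weighted blow-ups on which the vector field is elementary.
\end{problem}

The critical weight and the maximal weighting are already canonical. The main difficulty is that the level of the available contact pair may change from point to point.

\begin{problem}
Find an analogue of Theorem \ref{thm:loop} for differential forms, and apply it to foliations of codimension one.
\end{problem}

\appendix

\section{Proofs of Two Lemmas}

\subsection{Proof of Lemma \ref{lem:trees}}\label{app:trees}

Let $\mathfrak P_\mu$ be the space of polynomial vector fields of degree $\mu$. It is finite dimensional, and is zero for $\mu<-c$. It embeds $\g_0$-equivariantly in $\bigoplus_{a\le c}\operatorname{Hom}(P_a,P_{a+\mu})$, so the elements of $\mathfrak k$ act nilpotently on it.

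\emph{Step 1.} Let $\mathfrak r\subseteq U(\g)$ be the span of those products of homogeneous elements which have total degree $0$, and in which some factor has non-zero degree or lies in $\mathfrak k$. This is an algebra. We show by induction on $\mu$ that all its elements have trace zero on $\mathfrak P_\mu$.

The space $\mathfrak k$ is an ideal in $\g_0$. So the condition on the factors is preserved when two adjacent factors are replaced by their bracket. Reordering, we may therefore assume that our product either has the form $WG$ with $G\in\g_{-\nu}$ and $\nu>0$, or has all its factors in $\g_0$ and one of them in $\mathfrak k$. In the first case
\[ \tr(WG\,|\,\mathfrak P_\mu)=\tr(GW\,|\,\mathfrak P_{\mu-\nu})=0\]
by induction. In the second case, the subspaces $\mathfrak k^i\,\mathfrak P_\mu$ are $\g_0$-invariant and reach zero by Engel's theorem. The product maps each of them into the next, so its trace is zero.

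Thus $\mathfrak r$ acts on $\mathfrak P_\mu$ as a finite-dimensional algebra of nilpotent operators, which is a nilpotent algebra. Choose $M$ with $\mathfrak r^M\,\mathfrak P_\mu=0$ for all $\mu<0$.

\emph{Step 2.} Call the homogeneous elements of $\g$ of degree $\le\mu_0$ \emph{letters}. We define \emph{trees} recursively, in the spirit of Cayley's expansion of products of vector fields. If $G$ is a letter and $Y_1,\dots,Y_k$ are trees, with $k\ge0$, then
\[ Y=\ad Y_1\cdots\ad Y_k\,G\]
is a tree provided that its degree is negative. Its root is labelled by $G$ and has the children $Y_1,\dots,Y_k$. In a tree with non-zero value, all subtrees have degree in $[-c,-1/N]$. Hence each node has at most $N(c+\mu_0)$ children.

Call a node \emph{active} if its letter has non-zero degree or if it has at least two children. Every other node has exactly one child. Follow a path from a leaf to the root of a non-zero tree. Each subtree on the path is obtained from the preceding one by the action of an element of $U(\g)$. At an active node, this element is a sum of products containing a factor of non-zero degree, namely the letter or another child. If $M+1$ active nodes on the path carried subtrees of the same degree, the last of these subtrees would lie in $\mathfrak r^M\,\mathfrak P_\mu=0$. So a path contains at most $NcM$ active nodes. Since the number of children is bounded, there is a bound $b_0$ for the number of active nodes of a non-zero tree. In particular such a tree has at most $b_0$ letters of non-zero degree.

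\emph{Step 3.} We claim that $f\mapsto G_1\cdots G_kf(0)$ is a sum of functionals $f\mapsto Y_1\cdots Y_lf(0)$, where the $Y_i$ are trees which together use each of the letters $G_1,\dots,G_k$ exactly once. This follows by induction on $k$ from the identity
\[ Y_1\cdots Y_l\,G=\sum_{i_1<\dots<i_p}\big(\ad Y_{i_1}\cdots\ad Y_{i_p}G\big)\prod_{i\notin\{i_1,\dots,i_p\}}Y_i ,\]
where the product is taken in increasing order. Indeed, the first factor on the right is either a tree, or has non-negative degree and vanishes at the origin.

If $f\in P_a$ and $Y_1\cdots Y_lf(0)\ne0$, then $l\le Na$. The lemma follows with $C=Nb_0$. \qed

\subsection{Proof of Lemma \ref{lem:eigen}}\label{app:eigen}

Since $h(R)\subseteq K$, the operator $h$ acts $R$-linearly on each $K^j/K^{j+1}$. The ring $R/K$ is henselian. Factoring a monic polynomial which annihilates $h$ on $K/K^2$, we obtain an invariant decomposition
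\[ K/K^2=E_1\oplus E_0,\]
with $h$ invertible on $E_1$ and nilpotent on $E_0/\m E_0$.

Consider the maps $\m/\m^2\to K/\m K\to\m/\m^2$ induced by $h$ and by the inclusion. They commute with $h$, the first is surjective, and their composition is $h$. Hence the second identifies $E_1/\m E_1$ with the part of $\m/\m^2$ on which $h$ is invertible, which is non-zero by assumption. Let $u=(u_1,\dots,u_r)$ be elements of $K$ whose classes lie in $E_1$ and form a minimal set of generators. Their differentials are independent, and $h(u)\equiv au$ modulo $K^2$ with $a(0)$ invertible.

Suppose that $h(u)=au+e$ with the entries of $e$ in $K^j$, where $j\ge2$. Put
\[ Q=K^j/\big(K^{j+1}+(u)K^{j-1}\big).\]
The operator $h$ acts $R$-linearly on $Q$. It is nilpotent on $Q/\m Q$, which is a quotient of $\operatorname{Sym}^j(E_0/\m E_0)$. So the endomorphism $\psi\mapsto a\psi-h\psi$ of $Q^r$ is invertible modulo $\m$, and is surjective by Nakayama's lemma. Choose $\psi$ with entries in $K^j$ such that
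\[ e+h\psi-a\psi\equiv bu\pmod{K^{j+1}},\]
where $b$ is a matrix with entries in $K^{j-1}$. The entries of $b\psi$ lie in $K^{2j-1}\subseteq K^{j+1}$, so
\[ h(u+\psi)\equiv(a+b)(u+\psi)\pmod{K^{j+1}}.\]
Neither the classes of the $u_i$ modulo $K^2$ nor $a(0)$ have changed. The lemma follows by induction on $j$. \qed

\begin{thebibliography}{McQ20}

\bibitem[ATW24]{ATW} D. Abramovich, M. Temkin and J. W\l odarczyk, \emph{Functorial embedded resolution via weighted blowings up}, Algebra Number Theory \textbf{18} (2024).

\bibitem[Bel96]{Bel} A. Bella\"iche, \emph{The tangent space in sub-Riemannian geometry}, in Sub-Riemannian Geometry, Progr. Math. 144, Birkh\"auser, 1996.

\bibitem[BM88]{BM88} E. Bierstone and P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES \textbf{67} (1988).

\bibitem[BM97]{BM97} E. Bierstone and P. Milman, \emph{Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. \textbf{128} (1997).

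\bibitem[Can87]{Can} F. Cano, \emph{Desingularization strategies for three-dimensional vector fields}, Lecture Notes in Math. 1259, Springer, 1987.

\bibitem[CRS14]{CRS} F. Cano, C. Roche and M. Spivakovsky, \emph{Reduction of singularities of three-dimensional line foliations}, Comment. Math. Helv. \textbf{89} (2014).

\bibitem[Che43]{Che} C. Chevalley, \emph{On the theory of local rings}, Ann. of Math. \textbf{44} (1943).

\bibitem[Hir77]{Hir} H. Hironaka, \emph{Idealistic exponents of singularity}, in Algebraic Geometry, Johns Hopkins Univ. Press, 1977.

\bibitem[Hud24]{Hud} D. Hudson, \emph{On multiplicative weightings for Lie groupoids and Lie algebroids}, PhD thesis, University of Toronto, 2024, arXiv:2508.10276.

\bibitem[Loi26]{Loi} Y. Loizides, \emph{Weightings and Lie groupoids}, arXiv:2609.03731.

\bibitem[LM22]{LM2} Y. Loizides and E. Meinrenken, \emph{Singular Lie filtrations and weightings}, 2022.

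\bibitem[LM23]{LM} Y. Loizides and E. Meinrenken, \emph{Differential geometry of weightings}, Adv. Math. \textbf{424} (2023).

\bibitem[Mac01]{Mac} D. Maclagan, \emph{Antichains of monomial ideals are finite}, Proc. Amer. Math. Soc. \textbf{129} (2001).

\bibitem[McQ20]{McQ} M. McQuillan, \emph{Very functorial, very fast, and very easy resolution of singularities}, Geom. Funct. Anal. \textbf{30} (2020).

\bibitem[MP13]{MP} M. McQuillan and D. Panazzolo, \emph{Almost \'etale resolution of foliations}, J. Differential Geom. \textbf{95} (2013).

\bibitem[Mei26]{Mei} E. Meinrenken, \emph{An introduction to weightings along submanifolds}, arXiv:2601.10021.

\bibitem[Pan06]{Pan} D. Panazzolo, \emph{Resolution of singularities of real-analytic vector fields in dimension three}, Acta Math. \textbf{197} (2006).

\bibitem[Sei68]{Sei} A. Seidenberg, \emph{Reduction of singularities of the differential equation $A\,dy=B\,dx$}, Amer. J. Math. \textbf{90} (1968).

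\bibitem[Spi83]{Spi} M. Spivakovsky, \emph{A solution to Hironaka's polyhedra game}, in Arithmetic and Geometry II, Progr. Math. 36, Birkh\"auser, 1983.

\end{thebibliography}

\end{document}
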